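\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cl}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\gM}{\mathfrak M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\oB}{\overline{\mathcal B}}
\newcommand{\oA}{\overline{\mathcal A}}
\newcommand{\si}{\sigma}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}
\title{Complete integrability of Nakajima quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Nakajima quiver variety is an algebraically completely integrable system, with no restriction on the quiver, the dimension vector or the parameters. The Hamiltonians are explicit. They come from Mishchenko--Fomenko subalgebras with a singular shift, one for each vertex, and all their fibres on all symplectic leaves are Lagrangian. For a quiver without loops they generate a free and maximal Poisson-commutative subalgebra of the algebra of invariants, and this subalgebra has an exact quantisation. For any quiver we obtain a quantum integrable system on the quantised quiver variety and a finiteness theorem for its simple modules.
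\end{abstract}
\maketitle

\section*{Introduction}

Let $S$ be a smooth connected symplectic variety of dimension $2d$. A Poisson-commutative algebra of regular functions on $S$ has transcendence degree at most $d$, and it is called {\em complete} if this bound is attained. We speak of {\em algebraic} complete integrability if, moreover, the components of a general fibre are birational to commutative algebraic groups, not necessarily compact, on which the Hamiltonian vector fields are invariant.

Quiver varieties \cite{Na} resemble Hitchin's moduli spaces in many respects. The question whether they are all completely integrable is usually traced back to \cite{Na}; see \cite{CS,RS} for a discussion. Positive answers are known for special classes of quivers. Traces of oriented cycles suffice when there are enough of them. This happens for the Calogero--Moser spaces \cite{Wi}, and framed cyclic quivers were treated by Chalykh and Silantyev \cite{CS}. Quiver varieties of affine type {\sf A} are also integrable as Coulomb branches \cite{NT}. Star-shaped quivers \cite{FR} and complete multipartite graphs with legs \cite{Bo} receive Hamiltonians from Higgs fields or connections on $\PP^1$. Rayan and Schaposnik \cite{RS} obtained integrable systems for comet-shaped quivers under assumptions on the dimension vector. As far as we know, the general case has remained open.

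Our first main result settles it. We write down a Poisson-commutative algebra $\oB$ that is complete on every symplectic leaf of every quiver variety. All its fibres on a leaf are Lagrangian (Theorem~\ref{main}), and the system is algebraically completely integrable (Theorem~\ref{aci}).

The construction is related to a theorem of Molev and Yakimova \cite{MY}. For any $\mu\in\gl_R$, regular or not, the Mishchenko--Fomenko subalgebra $\oA_\mu$ is maximal Poisson-commutative among the invariants of the centraliser of $\mu$. A vertex of a quiver supplies such a situation. Here $\C^R$ is the sum of the spaces at the neighbouring vertices, and $\mu$ acts on the summands by distinct scalars. The algebra $\oB$ is generated by the resulting images of $\oA_\mu$.

The key idea of \cite{MY} is that a Poisson-commutative algebra of the largest possible transcendence degree is maximal once the differentials of its free generators are independent outside codimension two. Maximality then forces the graded image of any commutative lift to be the algebra itself. We apply this idea to quivers without loops and obtain our second main result. The algebra $\oB$ is free and maximal (Theorem~\ref{max}), and it is the graded image of a maximal commutative algebra of invariant differential operators (Theorem~\ref{quant}). These two statements concern the invariants before reduction; we do not assert maximality on an individual quiver variety. For arbitrary quivers we also prove an analogue of Ovsienko's finiteness theorem \cite{Ov} for Gelfand--Tsetlin modules (Corollary~\ref{fin}).

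Several other ideas are borrowed. By the duality of Adams, Harnad and Hurtubise \cite{AHH}, each vertex carries a Gaudin system, and the whole construction is akin to Hitchin systems on nodal curves \cite{Ne}. Our proof of isotropy is modelled on the work of Laumon \cite{La} and Ginzburg \cite{Gi} on the global nilpotent cone. The flows are linearised by the spectral curve method, as in \cite{Be}.

We work over $\C$ throughout.

\section{Preliminaries on quiver varieties}

\subsection{Moment maps and strata}\label{strata}
Let $Q$ be a finite graph without isolated vertices. Loops and multiple edges are allowed. Let $I$ be the set of vertices and $H$ the set of oriented edges. An element $h\in H$ has a target $t(h)$, an opposite $\bar h\ne h$, and a source $s(h)=t(\bar h)$. Put $H_i=\{h\mid t(h)=i\}$. Fix signs $\varepsilon(h)=-\varepsilon(\bar h)$ and nonzero vector spaces $V_i$ of dimensions $v_i$. The space
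\[
M=\bigoplus_{h\in H}\Hom(V_{s(h)},V_{t(h)})
\]
of collections $x=(x_h)$ has the symplectic form $\omega=\frac12\sum_h\varepsilon(h)\tr(dx_h\wedge dx_{\bar h})$.

We identify $\gl(V)$ with its dual by the trace form. The group $\widetilde G=\prod_{h}\GL(V_{t(h)})$ acts on $M$ by $x_h\mapsto g_hx_hg_{\bar h}^{-1}$. Its moment map has the components
\[
X_h=\varepsilon(h)\,x_hx_{\bar h}\in\gl(V_{t(h)}).
\]
The diagonal subgroup $G=\prod_i\GL(V_i)$, with Lie algebra $\mathfrak g$, has the moment map $\Phi=(\Phi_i)$, where $\Phi_i=\sum_{h\in H_i}X_h$. For a central element $\lambda\in\mathfrak g$ and a character $\theta$ of $G$, the {\em quiver variety} is
\[
\gM_{\lambda,\theta}=\Phi^{-1}(\lambda)^{\theta\text{-ss}}/\!\!/G
\]
with its reduced structure. Framed quiver varieties are included: one adds a vertex of dimension one and replaces a framing of dimension $w_i$ by $w_i$ edges \cite{CB}.

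The points of $\gM_{\lambda,\theta}$ are the closed orbits in the semistable locus. Grouping them by the conjugacy class of the stabiliser and taking connected components, we obtain finitely many {\em strata}. We use the following standard facts \cite{Na,BS}. The strata are smooth and they are the symplectic leaves of $\gM_{\lambda,\theta}$. If a smooth subvariety $Z$ consists of points of closed orbits lying over a stratum $S$, then $\omega|_Z$ is the pull-back of the symplectic form of $S$.

\subsection{Big open subsets}
An open subset is {\em big} if its complement has codimension at least two. For a matrix $X\in\gl_q$, let $\si_k(X)$ be the $k$-th elementary symmetric function of its eigenvalues. By \cite{Ko}, the non-regular matrices have codimension at least three. The differentials of $\si_1,\dots,\si_q$ at $X$ are independent exactly when $X$ is regular, and then they span the centraliser of $X$.

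\begin{lm}\label{mult}
Let $\dim P\le\dim P'$. The map $\Hom(P,P')\times\Hom(P',P)\to\gl(P)$ sending $(a,b)$ to $ba$ is a submersion on a big open subset. In particular, $ba$ is regular on a big open subset.
\end{lm}
\begin{proof}
It is a submersion wherever $a$ is injective or $b$ is surjective. The failure of both conditions has codimension at least two.
\end{proof}

The next lemma is a part of Kronecker's theory of matrix pencils.

\begin{lm}\label{pencil}
Let $P_0,P_1\colon E\to E'$ be linear maps, and let $g_k(z)\in E[z]$ have degree at most $d_k$ for $1\le k\le n$. Write $g_k(\infty)$ for the coefficient of $z^{d_k}$. Suppose that the vectors $g_k(z)$ are independent for every $z\in\PP^1$ and span $\ker(P_0+zP_1)$ for general $z$. Then the $\sum_k(d_k+1)$ coefficients of the $g_k$ are linearly independent.
\end{lm}
\begin{proof}
The $g_k$ define a subbundle $\mathcal K\cong\bigoplus_k\cO(-d_k)$ of $E\otimes\cO$ on $\PP^1$. Let $\mathcal N$ be the kernel of $E^*\otimes\cO\to\mathcal K^*$. The transposed pencil is a generically surjective map $E'^*\otimes\cO(-1)\to\mathcal N$. Hence $H^1(\mathcal N)=0$, and $E^*\to\bigoplus_kH^0(\cO(d_k))$ is onto. This is the assertion.
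\end{proof}

\section{The Hamiltonians and their fibres}

Choose numbers $z_h\in\C$ such that $z_h\ne z_{h'}$ whenever $h\ne h'$ have the same target. Set
\[
L_i(z)=\sum_{h\in H_i}\frac{X_h}{z-z_h}.
\]
Let $W_i\subset\C[M]^G$ be the span of the functions $\si_k(L_i(z))$, for all $k\ge1$ and all $z\notin\{z_h\mid h\in H_i\}$. It is finite-dimensional and graded. Put $W=\sum_iW_i$, and {\em let $\oB$ be the algebra generated by $W$}. The leading terms at $z_h$ and at infinity show that
\begin{equation}\label{cas}
\si_k(X_h)\in W_i\quad(h\in H_i)\qquad\text{and}\qquad\si_k(\Phi_i)\in W_i.
\end{equation}

The elements of $W_i$ are the classical Gaudin Hamiltonians in the variables $X_h$, $h\in H_i$, so they Poisson-commute. Different vertices involve different factors of $\widetilde G$. Therefore $\oB$ is Poisson-commutative.

To see the Mishchenko--Fomenko subalgebras, fix $i$ and write
\begin{equation}\label{not}
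V=V_i,\quad n=v_i,\quad U_h=V_{s(h)},\quad U=\bigoplus_{h\in H_i}U_h,\quad R=\dim U.
\end{equation}
Let $A\colon V\to U$ and $B\colon U\to V$ have the components $A_h=x_{\bar h}$ and $B_h=\varepsilon(h)x_h$. Let $\mu\in\gl(U)$ act on $U_h$ as $z_h$. Then $L_i(z)=B(z-\mu)^{-1}A$ and
\begin{equation}\label{dual}
\det(z-\mu)\det\big(u-L_i(z)\big)=\det\begin{pmatrix}z-\mu&A\\B&u\end{pmatrix}=u^{n-R}\det\big(uz-(AB+u\mu)\big).
\end{equation}
Recall that $\oA_\mu\subset\C[\gl(U)]$ is generated by the functions $X\mapsto\si_k(X+u\mu)$ with $u\in\C$. By \eqref{dual}, $W_i$ generates the pull-back of $\oA_\mu$ under $(A,B)\mapsto AB$.

\subsection{Isotropic subvarieties}
Let $\cO_0\subset\gl_n$ be the orbit of a matrix $X_0$. Its Kirillov--Kostant form $\omega_{\cO_0}$ pulls back to $d\tr(X_0k^{-1}dk)$ under $k\mapsto kX_0k^{-1}$. Let $f_0$ be the standard full flag in $\C^n$.

\begin{lm}\label{flag}
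Let $X$ and $f$ be morphisms from a smooth variety $Z$ to $\gl_n$ and to the variety of full flags. Suppose that $X$ preserves $f$ and acts on its successive quotients by scalars that are constant on $Z$. Write locally $f=gf_0$ with $g\in\GL_n$. Then the form
\[
\Omega(X,f)=d\tr(X\,dg\,g^{-1})
\]
does not depend on $g$. If $X(Z)$ lies in one orbit $\cO_0$, then $\Omega(X,f)=X^*\omega_{\cO_0}$.
\end{lm}
\begin{proof}
The matrix $b=g^{-1}Xg$ is upper triangular with a constant diagonal $\tau$. Replacing $g$ by $gp$, with $p$ upper triangular, adds the closed form $\sum_j\tau_j\,d\log p_{jj}$ to $\tr(X\,dg\,g^{-1})$. This proves the first claim.

For the second, write locally $X=kX_0k^{-1}$ and $g=kk_1^{-1}$. Then $b=k_1X_0k_1^{-1}$ and
\[
\tr(X\,dg\,g^{-1})=\tr(X_0k^{-1}dk)-\tr(X_0k_1^{-1}dk_1).
\]
Hence $\Omega(X,f)=X^*\omega_{\cO_0}-b^*\omega_{\cO_0}$. The upper triangular matrices in $\cO_0$ with diagonal $\tau$ form a Lagrangian subvariety \cite[Thm~3.3.7]{CG}, and subvarieties of an isotropic variety are isotropic \cite[Prop.~1.3.30]{CG}. So $b^*\omega_{\cO_0}=0$.
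\end{proof}

\begin{prop}\label{iso}
Let $Z\subset M$ be an irreducible locally closed subvariety on which $\Phi$ and all elements of $\oB$ are constant. Then $Z$ is isotropic.
\end{prop}
\begin{proof}
We may replace $Z$ by any dense open subset, and we assume it smooth.

By \eqref{cas}, the characteristic polynomial of each $x_hx_{\bar h}$ is constant on $Z$. There are only finitely many isomorphism classes of pairs $(x_h,x_{\bar h})$ with a given such polynomial. Indeed, a pair is the sum of an invertible pair, classified by the Jordan form of $x_hx_{\bar h}$, and a nilpotent pair, which is a sum of $\mathbb Z/2$-graded Jordan blocks. Thus we may assume that $Z$ lies in one $\widetilde G$-orbit. Then $X_h(Z)$ lies in one adjoint orbit $\cO_h$. On an orbit of a Hamiltonian action, the symplectic form is the pull-back of the Kirillov--Kostant form. Hence, up to a common sign,
\[
\omega|_Z=\sum_{i\in I}\ \sum_{h\in H_i}X_h^*\omega_{\cO_h}.
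\]
We show that each inner sum vanishes.

The polynomial $\det(u-L_i(z))\in\C(z)[u]$ is the same at all points of $Z$. Let $C\to\PP^1$ be a covering of degree $N$ by a smooth connected projective curve on which this polynomial splits. Over the field $\C(Z\times C)$, the matrix $L_i(z)$ preserves a full flag $f$, and it acts on the successive quotients by elements of $\C(C)$. The rational map $f$ from $Z\times C$ to the flag variety is defined outside codimension two, so its indeterminacy locus does not dominate $Z$. After shrinking $Z$, it is a morphism.

For $c\in C$ with $z(c)\ne z_h,\infty$, Lemma~\ref{flag} gives a $2$-form
\[
\Omega_c=\Omega\big(L_i(z(c)),f(\cdot,c)\big)
\]
on $Z$, which depends holomorphically on $c$. Fix a point of $Z$ and two tangent vectors $\xi,\xi'$ at it. Consider the differential $\eta=\Omega_c(\xi,\xi')\,dz$ on $C$.

Let $c$ lie over $z_h$, with ramification index $m_c$. The matrix $(z-z_h)L_i(z)$ has no pole at $c$ and takes the value $X_h$ there. So $\eta$ has at most a simple pole at $c$. By Lemma~\ref{flag}, its residue is $m_c\,X_h^*\omega_{\cO_h}(\xi,\xi')$.

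At a point over infinity, $zL_i(z)$ has no pole and takes the value $\Phi_i$. This value is constant on $Z$, so the same lemma shows that the residue is zero. The residue theorem now gives $N\sum_{h\in H_i}X_h^*\omega_{\cO_h}(\xi,\xi')=0$.
\end{proof}

The elements of $\oB$ define regular functions on $\gM_{\lambda,\theta}$. By a {\em fibre} we mean a nonempty common level set of these functions.

\begin{thm}\label{main}
Let $Q$, $(v_i)$, $\lambda$ and $\theta$ be arbitrary, and let $S$ be a symplectic leaf of $\gM_{\lambda,\theta}$. Then $\oB$ is complete on $S$, and every fibre of $\oB$ in $S$ is a Lagrangian subvariety.
\end{thm}
\begin{proof}
Let $\dim S=2d$, and let $F$ be an irreducible component of a fibre. Choose a smooth irreducible $Z\subset\Phi^{-1}(\lambda)$ that consists of points of closed orbits over $F$ and dominates $F$. By Proposition~\ref{iso} and Section~\ref{strata}, $F$ is isotropic. Hence $\dim F\le d$, and $\oB|_S$ has transcendence degree at least $d$. Since $\oB$ is Poisson-commutative, the degree equals $d$. Every component of every fibre then has dimension at least $d$, so it is Lagrangian.
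\end{proof}

\subsection{Linearisation of the flows}
By generic smoothness, a general fibre in $S$ is smooth and its tangent spaces are spanned by the Hamiltonian vector fields of $\oB$.

\begin{thm}\label{aci}
Let $F$ be a component of a general fibre of $\oB$ in $S$. Then $F$ is birational to a connected commutative algebraic group, in such a way that the Hamiltonian vector fields of $\oB$ become invariant.
\end{thm}
\begin{proof}
Let $Y\subset M$ be the level set of $\oB$ corresponding to $F$. For a vertex $i$, put $D_i=\infty+\sum_{h\in H_i}z_h$ and $\mathcal L_i=\Omega^1_{\PP^1}(D_i)$. The Higgs field $L_i(z)dz$ defines a spectral curve $\pi\colon\Sigma_i\to\PP^1$ in the total space of $\mathcal L_i$. This projective curve, which may be non-reduced, is the same for all $x\in Y$. We have $\pi_*\cO_{\Sigma_i}=\bigoplus_{0\le k<v_i}\mathcal L_i^{-k}$, and each $x\in Y$ makes $V_i\otimes\cO$ a module over this sheaf of algebras.

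Since $\deg\mathcal L_i\ge0$, the sheaf $\pi_*\cO_{\Sigma_i}(-D_i)$ has no nonzero sections. Hence line bundles on $\Sigma_i$ with a trivialisation over $\pi^{-1}(D_i)$ are parametrised by a commutative group scheme \cite[Sect.~8.1]{BLR}. Its identity component $J_i$ is an algebraic group with Lie algebra $H^1(\pi_*\cO_{\Sigma_i}(-D_i))$. Put $J=\prod_iJ_i$.

Take $\ell\in J$ and $x\in Y$. Tensoring $V_i\otimes\cO$ with $\ell_i$ over $\pi_*\cO_{\Sigma_i}$ gives a Higgs bundle $\mathcal E_i$, whose fibres at the points of $D_i$ are identified with $V_i$. All $\mathcal E_i$ are trivial bundles for $(\ell,x)$ in an open neighbourhood of $\{1\}\times Y$. In that case global sections identify the fibre at $z_h$ with the fibre at infinity, which gives an element $g_h\in\GL(V_i)$. Set $\ell\cdot x=(g_h)\,x$.

Trivialise $\mathcal E_i$ by its fibre at infinity. Its Higgs field then has the residues $g_hX_hg_h^{-1}$, so it is the Higgs field of $\ell\cdot x$. The spectral curve and the residue at infinity are unchanged. Thus $\ell\cdot x\in Y$ and $\Phi(\ell\cdot x)=\Phi(x)$. The construction is $G$-equivariant, and $\ell'\cdot(\ell\cdot x)=(\ell'\ell)\cdot x$ where both sides are defined.

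Let $u$ be the fibre coordinate on $\mathcal L_i$ given by $dz$. By Serre duality, the Lie algebra of $J_i$ is spanned by the classes of the principal parts $u^k/(z-w)$, with $w\notin D_i$ and $0\le k<v_i$. Such a class deforms the trivial bundle by the transition matrix $1+\epsilon L_i(z)^k/(z-w)$ at $w$, where $\epsilon^2=0$. The polar part of this matrix is $\epsilon L_i(w)^k/(z-w)$, which vanishes at infinity. Therefore
\[
g_h=1\pm\epsilon\,\frac{L_i(w)^k}{w-z_h}\qquad(h\in H_i),
\]
with a common sign. Up to a constant factor, this is the Hamiltonian vector field of $\tr L_i(w)^{k+1}$. These traces generate $\oB$. So the vector fields of $J$ on $Y$ are exactly the Hamiltonian vector fields of $\oB$.

Restrict to the points $x$ of closed orbits over $F$. The image of $\ell\cdot x$ in $\gM_{\lambda,\theta}$ is defined for $\ell$ near $1$ and depends only on the orbit of $x$. We obtain a rational map from $J\times F$ to $\gM_{\lambda,\theta}$. In an analytic neighbourhood of $\{1\}\times F$ it is given by commuting Hamiltonian flows, which preserve $F$. Hence it is a rational action of $J$ on $F$. By Weil's theorem \cite{We}, the action is regular on a birational model of $F$. Its vector fields span the tangent spaces, so there is an open orbit, and this orbit is a quotient group of $J$.
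\end{proof}

\section{Maximal Poisson-commutative subalgebras}

We begin with a consequence of Proposition~\ref{iso}, valid for any quiver.

\begin{lm}\label{alg}
If $f\in\C[M]^G$ Poisson-commutes with $\oB$, then $f$ is algebraic over $\oB$.
\end{lm}
\begin{proof}
Let $x\in M$ be general, and let $T$ be the common kernel of $d_x\oB$ and $d_x\Phi$. This is the tangent space of a fibre of $(\oB,\Phi)$, so $T\subset T^\perp$ by Proposition~\ref{iso}. The space $T^\perp$ is spanned by the Hamiltonian vectors of $\oB$ and of the components of $\Phi$. Hence $d_xf$ vanishes on $T$, and
\[
d_xf=\beta+d_x\langle\Phi,Y\rangle\qquad\text{with }\beta\in d_x\oB,\ Y\in\mathfrak g.
\]
Both $d_xf$ and $\beta$ vanish on $\mathfrak g\cdot x$. So $Y$ annihilates the tangent space of the orbit $G\Phi(x)$.

The level sets of the functions $\si_k$ on $\mathfrak g$ are finite unions of orbits. Therefore a general orbit in $\overline{\Phi(M)}$ is open in its level set in this variety. On the tangent space of $\overline{\Phi(M)}$, the covector $Y$ is then a combination of the $d\si_k$. By \eqref{cas}, $d_xf\in d_x\oB$, and the claim follows.
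\end{proof}

For the rest of this section, $Q$ has no loops.

\subsection{A single vertex}
Use the notation \eqref{not} and write $L=L_i$. The pairs $(A,B)$ form a direct summand $M_i=\Hom(V,U)\oplus\Hom(U,V)$ of $M$. We have $\si_k(L(z))=\si_k((z-\mu)^{-1}AB)$, and this vanishes for $k>\min(n,R)$. For $1\le k\le\min(n,R)$, the expansion in principal minors shows that
\[
N_k(z)=\si_k(L(z))\prod_{h\in H_i}(z-z_h)^{\min(k,\dim U_h)}
\]
is a polynomial in $z$ of degree at most
\[
d_k=\sum_{h\in H_i}\min(k,\dim U_h)-k.
\]
The coefficient $N_k(\infty)$ of $z^{d_k}$ is $\si_k(BA)$. The coefficients of all the $N_k$ span $W_i$.

\begin{prop}\label{vertex}
The differentials of the $\sum_k(d_k+1)$ coefficients of the polynomials $N_k$ are linearly independent on a big open subset of $M_i$.
\end{prop}
\begin{proof}
Suppose first that $R\le n$. The coefficients are pull-backs of generators of $\oA_\mu$, and their number is
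\[
\sum_{k=1}^R(d_k+1)=\frac12\Big(R^2-\sum_h(\dim U_h)^2\Big)+R=\frac12\dim(\GL(U)\mu)+R.
\]
By \cite[Prop.~2.4 and its proof, Cor.~2.5]{MY}, the differentials of $\oA_\mu$ span a space of this dimension at all points of a big open subset of $\gl(U)$. It remains to apply Lemma~\ref{mult} to the map $(A,B)\mapsto AB$.

Suppose now that $R>n$. We work in the big open subset where $B$ is surjective. Let $\Gamma_z$ be the locus where $dN_1(z),\dots,dN_n(z)$ are dependent. We first show that the union of the $\Gamma_z$ over $z\in\PP^1$ has codimension at least two.

\smallskip
{\em The points $z\ne z_h$.} The map $(A,B)\mapsto L(z)$ is a submersion, and so is $(A,B)\mapsto BA$, which replaces it at infinity. Hence $\Gamma_z$ is the preimage of the non-regular matrices and has codimension at least three. The union over these $z$ has codimension at least two.

\smallskip
{\em The point $z=z_h$.} Put $r=\dim U_h$. For $k\le r$, the function $N_k(z_h)$ is a nonzero multiple of $\si_k(B_hA_h)=\si_k(A_hB_h)$. If $r\ge n$, Lemma~\ref{mult} gives the required bound.

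Let $r<n$ and put $q=n-r$. Outside codimension two, $A_h$ is surjective, $B_h$ is injective and $A_hB_h$ is regular. Then the first $r$ functions have independent differentials. They do not involve the remaining components $A',B'$ of $A,B$. So it is enough to prove that the last $q$ functions have independent differentials with respect to $(A',B')$ outside codimension two.

Let $L'=\sum_{h'\ne h}X_{h'}/(z_h-z_{h'})$, the sum being over $H_i$. Evaluate $(z-z_h)^r\det(u-L(z))$ at $z_h$. Up to nonzero factors, the last $q$ functions are the coefficients of $u^{q-1},\dots,u^0$ in
\[
\det\begin{pmatrix}0&A_h\\B_h&u-L'\end{pmatrix}=c\,\det(uE-T).
\]
Here $E$ and $T$ are the maps $\ker A_h\to\operatorname{coker}B_h$ induced by the identity and by $L'$, and $c\ne0$ depends only on $(A_h,B_h)$ and the choice of bases. Since $R-r>q$, Lemma~\ref{mult} shows that $(A',B')\mapsto T$ is a submersion on a big open subset.

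The kernel of $E$ is isomorphic to that of $A_hB_h$, so it has dimension at most one. If $E$ is invertible, the $q$ coefficients have independent differentials whenever $E^{-1}T$ is regular. This fails in codimension at least three. The case of corank one occurs only on a divisor, so there it suffices to find one suitable $T$. Take $E=\operatorname{diag}(1,\dots,1,0)$ and $T=\operatorname{diag}(t_1,\dots,t_q)$. Then
\[
\det(uE-T)=-t_q\prod_{j<q}(u-t_j),
\]
and its $q$ coefficients are independent functions of the $t_j$. Thus $\Gamma_{z_h}$ has codimension at least two.

\smallskip
{\em Conclusion.} Fix $(A,B)$ outside all the $\Gamma_z$. Write a covector as a pair $(\beta,\alpha)$, with the value $\tr(\beta\,\delta A)+\tr(\alpha\,\delta B)$ on $(\delta A,\delta B)$. The conditions
\[
\big(\beta(z-\mu),\,(z-\mu)\alpha\big)\in\{(YB,AY)\mid Y\in\gl(V)\},\qquad\beta A=B\alpha
\]
define the kernel of a pencil that is linear in $z$. For $z\ne z_h$, this kernel consists of the pairs
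\[
\big(YB(z-\mu)^{-1},\,(z-\mu)^{-1}AY\big)\qquad\text{with }[Y,L(z)]=0.
\]
Since $L(z)$ is regular, it is spanned by $dN_1(z),\dots,dN_n(z)$. Lemma~\ref{pencil} completes the proof.
\end{proof}

\subsection{Gluing along the edges}
For an edge $e=\{h,\bar h\}$, put $r_e=\min(v_{s(h)},v_{t(h)})$. Let $C_e$ be the span of the functions $\si_k(x_hx_{\bar h})$ with $1\le k\le r_e$. By \eqref{cas}, $C_e\subset W_{s(h)}\cap W_{t(h)}$.

\begin{thm}\label{max}
Suppose that $Q$ has no loops. Then
\begin{itemize}
\item[({\sf i})] $\oB$ is freely generated by any homogeneous basis of $W$, and
\[
\dim W=\sum_i\dim W_i-\sum_er_e;
\]
\item[({\sf ii})] $\oB$ is a maximal Poisson-commutative subalgebra of $\C[M]^G$.
\end{itemize}
\end{thm}
\begin{proof}
Orient each edge $e=\{h,\bar h\}$ so that $v_{s(h)}\le v_{t(h)}$. Consider the points $x$ at which Proposition~\ref{vertex} holds for every vertex and each of the matrices $X_{\bar h}\in\gl(V_{s(h)})$ is regular. By Lemma~\ref{mult}, they contain a big open subset of $M$.

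Take such an $x$. Suppose that $F=\sum_iF_i$, with $F_i\in W_i$, satisfies $d_xF=0$. The variables of the edge $e$ occur only in $F_{t(h)}$ and $F_{s(h)}$, and they enter through $X_h$ and $X_{\bar h}$, respectively. Hence the partial differentials along $e$ have the form
\[
d_eF_{t(h)}=d\tr(YX_h),\qquad d_eF_{s(h)}=d\tr(Y'X_{\bar h}),
\]
and their sum is zero. The factor of $\widetilde G$ indexed by $\bar h$ fixes $X_h$ and conjugates $X_{\bar h}$. Evaluating the sum on its orbit gives $[Y',X_{\bar h}]=0$. Since $X_{\bar h}$ is regular, $d_eF_{s(h)}=d_xc_e$ for some $c_e\in C_e$.

For each edge, subtract $c_e$ from $F_{s(h)}$ and add it to $F_{t(h)}$. This does not change $F$. Afterwards $d_xF_i=0$ for all $i$, so $F_i=0$ by Proposition~\ref{vertex}. Therefore $F=0$.

We conclude that a basis of $W$ has independent differentials on a big open subset. The same argument shows that the kernel of $\bigoplus_iW_i\to W$ is isomorphic to $\bigoplus_eC_e$. This proves ({\sf i}).

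By \cite[Thm~1.1]{PPY}, homogeneous polynomials whose differentials are independent on a big open subset generate an algebraically closed subalgebra of the polynomial ring. Together with Lemma~\ref{alg}, this proves ({\sf ii}).
\end{proof}

\begin{ex}
Take two vertices of dimension $n$ joined by $m$ edges. Then
\[
L_1(z)=\sum_{j=1}^m\frac{a_jb_j}{z-z_j},\qquad L_2(z)=-\sum_{j=1}^m\frac{b_ja_j}{z-z'_j},
\]
and $d_k=(m-1)k$ at both vertices. The algebra $\oB$ has $(m-1)n^2+n$ free generators.
\end{ex}

\section{Quantisation}

Let $Q$ be arbitrary again. Let $\cD$ be the Weyl algebra of $M$, that is, the algebra of differential operators on the space of representations of an orientation of $Q$. We filter it by total degree, so that $\gr\cD=\C[M]$. Symmetrising the entries of the $X_h$ gives a Lie algebra homomorphism $\operatorname{Lie}\widetilde G\to\cD$. Let $\widehat\Phi$ be its restriction to $\mathfrak g$.

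We recall the quantum Gaudin algebra \cite{FFR,Ta,Ry}. It is the image of the Feigin--Frenkel centre of $\gl(V_i)$ under the homomorphism
\[
Yt^{-r}\mapsto\sum_{h\in H_i}(z-z_h)^{-r}\,Y^{(h)}\in\bigotimes_{h\in H_i}\mathcal U(\gl(V_i)).
\]
This image is commutative, consists of $\GL(V_i)$-invariants and does not depend on $z$. For every $z$ and $k\le v_i$, it contains an element of degree $k$ with the symbol $\si_k(L_i(z))$.

Let $\cB\subset\cD^G$ be generated by the images of these algebras for all vertices. It is commutative, because different vertices involve different factors of $\widetilde G$. Every homogeneous element of $W$ is the symbol of an element of $\cB$. Hence $\oB\subset\gr\cB$.

\begin{thm}\label{quant}
For any $Q$, the algebra $\gr\cB$ is algebraic over $\oB$. If $Q$ has no loops, then $\gr\cB=\oB$, and $\cB$ is a free and maximal commutative subalgebra of $\cD^G$.
\end{thm}
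\begin{proof}
The algebra $\gr\cB$ is Poisson-commutative and lies between $\oB$ and $\C[M]^G$. So the first claim follows from Lemma~\ref{alg}, and the equality follows from Theorem~\ref{max}. Lifts of free generators of $\oB$ then generate $\cB$ freely. If $a\in\cD^G$ commutes with $\cB$, its symbol lies in $\oB$. Subtracting an element of $\cB$ lowers the degree of $a$, and induction gives $a\in\cB$.
\end{proof}

For a character $\lambda$ of $\mathfrak g$, let $\mathcal I_\lambda\subset\cD$ be the left ideal generated by all $\widehat\Phi(Y)-\lambda(Y)$. The {\em quantised quiver variety} is the algebra $\cD_\lambda=(\cD/\mathcal I_\lambda)^G$. It is a quotient of $\cD^G$. We assume that it is nonzero.

\begin{cl}\label{fin}
Let $Q$, $(v_i)$ and $\lambda$ be arbitrary.
\begin{itemize}
\item[({\sf i})] The image of $\cB$ in $\cD_\lambda$ contains $\frac12\operatorname{GKdim}\cD_\lambda$ algebraically independent elements.
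\item[({\sf ii})] For every character $\chi$ of $\cB$, the module $\cD_\lambda/\cD_\lambda\ker\chi$ has finite length. Hence only finitely many simple $\cD_\lambda$-modules contain a $\cB$-eigenvector with eigenvalue $\chi$.
\end{itemize}
\end{cl}
\begin{proof}
({\sf i}) The algebra $\gr\cD_\lambda$ is a Poisson quotient of $\C[M]^G$ supported on $\gM_{0,0}$. Its support is therefore a union of leaves. Let $S$ be one of the largest dimension $2d$, so that $2d=\operatorname{GKdim}\cD_\lambda$. By Theorem~\ref{main}, there are $d$ homogeneous elements of $W$ that are algebraically independent on $S$. Their lifts to $\cB$ are algebraically independent in $\cD_\lambda$, since the top part of a relation would give a relation on $S$.

({\sf ii}) Put $\mathcal N=\cD/(\mathcal I_\lambda+\cD\ker\chi)$. The functions $\Phi$ and $W$ vanish on the support of $\gr\mathcal N$. By Proposition~\ref{iso}, this support has dimension at most $\frac12\dim M$. So $\mathcal N$ is holonomic and has finite length.

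Since $G$ is reductive, $\mathcal N^G=\cD_\lambda/\cD_\lambda\ker\chi$, and $(\cD\mathcal N')^G=\mathcal N'$ for every submodule $\mathcal N'\subset\mathcal N^G$. Thus $\mathcal N^G$ has finite length as well. A simple module with an eigenvector of eigenvalue $\chi$ is a quotient of it.
\end{proof}

\end{document}
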